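\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsthm,amssymb}
\usepackage{a4wide}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{claim*}{Claim}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\newcommand{\ind}{\mathop{\mathpalette\Ind{}}}
\newcommand{\NTP}{NTP$_{2}$}
\newcommand{\TP}{TP$_{2}$}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\ist}{\mathrm{ist}}
\newcommand{\Qq}{\mathbb{Q}}
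\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Strict independence in NTP$_2$ theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every \NTP{} theory is resilient, answering a question of Ben Yaacov and Chernikov. It follows that in every \NTP{} theory strict non-forking over an extension base is symmetric and coincides with strict independence and with witness independence. Kaplan and Usvyatsov had proved this under the assumption of resilience. We extend their theorem from pairs to arbitrary families of tuples, and show that in \NTP{} theories strictly non-forking sequences are strictly independent over any set. On the other hand, we construct two triples in a real closed field which do not fork over one another over a model, but are not strictly independent.
\end{abstract}

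\maketitle

\section{Introduction}

\subsection{Background}

Outside simple theories non-forking is not symmetric, and a Morley sequence need not witness dividing. Shelah \cite{Sh09} introduced strict non-forking in order to recover part of what is lost. Roughly, $a\ind^{\st}_{A}b$ means that $a$ and $b$ do not fork over one another, and that this can be maintained when $b$ is enlarged. The notion plays a central role in the work of Chernikov and Kaplan \cite{CK} on forking and dividing in \NTP{} theories.

The definition treats $a$ and $b$ differently. Kaplan and Usvyatsov \cite{KU} compared it with two notions which are visibly symmetric, strict independence and witness independence. Their main theorem \cite[Theorem 6.8]{KU} says that all three agree for pairs of tuples over an extension base, provided that the theory is \emph{resilient}. For \NTP{} theories they obtained some of the implications, partly under additional hypotheses on Lascar invariant types. Their paper ends with six problems, which ask among other things whether resilience can be weakened to \NTP{}, and what the theorem should say about more than two tuples.

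Resilience was defined by Ben Yaacov and Chernikov \cite{BYC}. They showed that it holds in simple and in dependent theories and that it implies \NTP{}, and they asked whether the converse is true \cite[Question 4.14]{BYC}. Resilience has since been verified in further examples (see \cite{Mo}), but the question is still listed as open in \cite[Problem 2.18]{CW}. The closest recent work on the problems of \cite{KU} that we know of is by Chernikov \cite[Section 4]{Ch26}. He gives positive answers to Problems 10.1 and 10.2 there for dependent theories with left totally trivial forking, a class which includes the monadically NIP theories.

\subsection{Overview}

Our first result is that \NTP{} and resilience are the same, Theorem \ref{thm:resilient}. We prove this in the form of a local character property: $T$ is \NTP{} if and only if for every set $A$, every tuple $c$ and every family $(a_{s})$ of more than $|T|+|c|$ tuples there is some $s$ with
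\[
c\ind^{d}_{Aa_{\neq s}}a_{s}.
\]
The proof has two steps. In the first, \NTP{} is used to make arbitrarily long disjunctions divide with a uniform degree of inconsistency. In the second, we take a counterexample in which this degree is minimal and obtain \TP{} for a formula in which the object and parameter variables have changed places.

Consequently the main theorem of \cite{KU} holds in every \NTP{} theory, Theorem \ref{thm:pairs}. This answers \cite[Problems 10.3 and 10.6]{KU}. The remaining hypotheses of that theorem cannot be removed. Symmetry fails over every set which is not an extension base (Remark \ref{rem:base}), and strict non-forking agrees with strict invariance over all models only when the \NTP{} theory is dependent (Proposition \ref{prop:nip}).

We then go beyond pairs. Theorem \ref{thm:families} says that in an \NTP{} theory a family $(a_{i})$ is strictly independent over an extension base $A$ if and only if it is witness independent, if and only if its members can be enlarged to sufficiently saturated models $M_{i}$ with $M_{\neq i}\ind_{A}M_{i}$ for all $i$. This is the analogue asked for in \cite[Problem 10.5]{KU}. We also prove ``Shelah's Lemma'' for \NTP{} theories: over any set, strictly non-forking sequences are strictly independent, Theorem \ref{thm:shelah}. This was asked for resilient theories in \cite[Problem 10.4]{KU}. Along the way we see that in any theory an indiscernible witness is strictly independent, Corollary \ref{cor:witness}, which settles \cite[Problem 10.2]{KU}.

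One would like to dispense with the enlargements altogether, and \cite[Problem 10.1]{KU} asks whether $a\ind_{M}b$ and $b\ind_{M}a$ together imply $a\ind^{\st}_{M}b$. In Section \ref{sec:example} we show that this fails in real closed fields, even when both types are finitely satisfiable in $M$. Section \ref{sec:problems} states what we leave open.

\section{Preliminaries}

\subsection{Notations}

We work in a monster model of a complete $L$-theory $T$. Tuples are small, but may be infinite. For a family $(a_{s})_{s\in X}$ and $U\subseteq X$ we write $a_{U}$ for $(a_{s})_{s\in U}$, and we use $a_{\neq s}$ and $a_{<s}$ similarly. The symbols $\ind$ and $\ind^{d}$ stand for non-forking and non-dividing. Sequences have length $\omega$ unless we say otherwise.

A formula $\varphi(x,b)$ \emph{$k$-divides} over $A$ if some $A$-indiscernible sequence $(b^{t})_{t<\omega}$ with $b^{0}=b$ makes $\{\varphi(x,b^{t})\mid t<\omega\}$ $k$-inconsistent. Sequences $I_{i}=(a_{i}^{t})_{t<\omega}$, $i\in X$, are \emph{mutually indiscernible} over $B$ if each $I_{i}$ is indiscernible over $BI_{\neq i}$. A \emph{path} through these sequences is a tuple of the form $(a_{i}^{t_{i}})_{i\in X}$.

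\subsection{Forking and dividing}

The next two facts hold in any theory.

\begin{fact}\label{fac:basic}
(See \cite{Ad} and \cite[Section 7.1]{TZ}.)
\begin{enumerate}
\item $a\ind^{d}_{A}b$ if and only if for every $A$-indiscernible $I$ starting with $b$ there is $I'\equiv_{Ab}I$ which is indiscernible over $Aa$. In this case a formula $\varphi(x,b)$ which $k$-divides over $A$ also $k$-divides over $Aa$.
\item Both $\ind$ and $\ind^{d}$ are monotone, have finite character, and satisfy base monotonicity (if $a\ind_{A}bc$ then $a\ind_{Ab}c$) and left transitivity (if $b\ind_{A}c$ and $a\ind_{Ab}c$ then $ab\ind_{A}c$).
\item (Extension) If $a\ind_{A}b$, then for every $d$ there is $a'\equiv_{Ab}a$ with $a'\ind_{A}bd$.
\end{enumerate}
\end{fact}

\begin{fact}\label{fac:extract}
(Ramsey and compactness; see \cite[Claim 3.10]{KU}.) Let $A\subseteq B$, let $I_{i}$, $i\in X$, be $A$-indiscernible sequences, and let $\pi$ be a partial type over $B$ realized by every path. Then there are $I_{i}'\equiv_{A}I_{i}$ which are mutually indiscernible over $B$ and all of whose paths realize $\pi$. In particular, if all paths have the same type over $B$, we may take $I_{i}'$ to have the same first term as $I_{i}$.
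\end{fact}

\subsection{\NTP{} and resilient theories}

\begin{defn}
A formula $\varphi(x,y)$ has \emph{\TP{}} if for some $k$ there is an array $(a_{i,j})_{i,j<\omega}$ such that $\{\varphi(x,a_{i,j})\mid j<\omega\}$ is $k$-inconsistent for every $i$, and $\{\varphi(x,a_{i,\eta(i)})\mid i<\omega\}$ is consistent for every $\eta\colon\omega\to\omega$. The theory $T$ is \emph{\NTP{}} if no formula has \TP{}.
\end{defn}

It makes no difference if $\varphi$ is allowed parameters, since they can be appended to the tuples $a_{i,j}$. A set $A$ is an \emph{extension base} if no type over $A$ forks over $A$. Every model is an extension base.

\begin{fact}\label{fac:forkdiv}
\cite[Theorem 1.2]{CK} ($T$ \NTP{}) A formula which forks over an extension base divides over it.
\end{fact}

\begin{defn}
\cite[Definition 4.8]{BYC} $T$ is \emph{resilient} if there are no indiscernible sequence $(a_{i})_{i\in\Zz}$ and formula $\varphi(x,y)$ such that $\{\varphi(x,a_{i})\mid i\in\Zz\}$ is consistent and $\varphi(x,a_{0})$ divides over $a_{\neq0}$.
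\end{defn}

\begin{fact}\label{fac:resilient}
\cite[Section 4]{BYC} Resilient theories are \NTP{}.
\end{fact}

\section{Basic notions}

We recall the notions studied in \cite{KU}. For strict non-forking we use the equivalent form given in \cite[Lemma 3.3]{KU}.

\begin{defn}
We write $a\ind^{\st}_{A}b$ if for every $d$ there is $a'\equiv_{Ab}a$ such that $a'\ind_{A}bd$ and $bd\ind^{d}_{A}a'$. A sequence $(a_{i})$ is \emph{strictly non-forking} over $A$ if $a_{i}\ind^{\st}_{A}a_{<i}$ for all $i$.
\end{defn}

Equivalently, $\tp(a/Ab)$ has a global extension $p$ which does not fork over $A$, such that $B\ind^{d}_{A}a'$ whenever $B\supseteq Ab$ and $a'\models p|_{B}$. If $p$ can be chosen Lascar invariant over $A$, one writes $a\ind^{\ist}_{A}b$ and speaks of \emph{strict invariance}.

\begin{defn}
An infinite $A$-indiscernible sequence $I$ containing $a$ is a \emph{witness} over $A$ if, whenever $\varphi(x,y)\in L(A)$ and $\varphi(x,a)$ divides over $A$, the set $\{\varphi(x,a')\mid a'\in I\}$ is inconsistent.
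\end{defn}

Our witnesses are thus the indiscernible witnesses of \cite{KU}.

\begin{fact}\label{fac:witness}
($T$ \NTP{}) Over an extension base every tuple starts a witness.
\end{fact}

Over models this is proved in \cite{CK}; see also \cite[Section 2.2]{BYC}. Given an extension base $A$ and a tuple $a$, choose a model $M\supseteq A$ with $M\ind_{A}a$. By Fact \ref{fac:basic}(1), a witness over $M$ starting with $a$ is also a witness over $A$.

\begin{defn}
A family of tuples $(a_{i})_{i\in X}$ is called:
\begin{enumerate}
\item \emph{strictly independent} over $A$ if for all $A$-indiscernible sequences $I_{i}$ starting with $a_{i}$ there are $I_{i}'\equiv_{Aa_{i}}I_{i}$ which are mutually indiscernible over $A$;
\item \emph{witness independent} over $A$ if there are witnesses $I_{i}$ over $A$, starting with $a_{i}$, which are mutually indiscernible over $A$;
\item \emph{weakly independent} over $A$ if $a_{\neq i}\ind^{d}_{A}a_{i}$ for all $i\in X$.
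\end{enumerate}
\end{defn}

By compactness, a family is strictly independent as soon as its finite subfamilies are. By Fact \ref{fac:basic}(1), strict independence implies weak independence. The following is immediate from the definition of a witness.

\begin{obs}\label{obs:witness}
If a witness over $A$ starting with $a$ is indiscernible over $Ae$, then $e\ind^{d}_{A}a$.
\end{obs}

\begin{lem}\label{lem:add}
Suppose that the sequences $I_{i}$, $i<n$, start with $a_{i}$ and are mutually indiscernible over $Aeb$, and that $eI_{<n}\ind^{d}_{A}b$. Let $J$ be an $A$-indiscernible sequence starting with $b$. Then there are $I_{i}'\equiv_{Aa_{i}}I_{i}$ and $J'\equiv_{Ab}J$ such that $I_{0}',\dots,I_{n-1}',J'$ are mutually indiscernible over $Ae$.
\end{lem}

\begin{proof}
By Fact \ref{fac:basic}(1) we may assume that $J$ is indiscernible over $AeI_{<n}$. Given a path, we can replace its last entry by $b$, and then the other entries by $a_{<n}$, without changing its type over $Ae$. Now apply Fact \ref{fac:extract}.
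\end{proof}

\section{The main lemma}

In this section we prove that \NTP{} theories are resilient. We begin with a statement about disjunctions, whose point is that $K$ does not depend on $n$. Moving off the diagonal of an indiscernible array, as we do in the proof, is an idea from the treatment of array dividing in \cite[Section 1]{BYC}. A similar tree of conjugates is used to make disjunctions quasi-divide in \cite[Section 2.3]{KR}, following an idea of Hanson.

\begin{lem}\label{lem:disjunction}
($T$ \NTP{}) Let $\varphi(x,y)\in L(B)$ and $k<\omega$. There is $K<\omega$ with the following property. If $C\supseteq B$, $1\le n<\omega$, and $\varphi(x,b_{i})$ $k$-divides over $Cb_{<i}$ for each $i<n$, then $\bigvee_{i<n}\varphi(x,b_{i})$ $K$-divides over $C$.
\end{lem}

\begin{proof}
By \NTP{} and compactness, choose $K$ so that there is no array with $K$ infinite rows in which $\varphi$ is $k$-inconsistent along each row and consistent along each path.

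Let $b=(b_{0},\dots,b_{n-1})$. By induction on the length of $\nu$, use the hypothesis to choose tuples $d_{\nu}$ for non-empty $\nu\in\omega^{\le n}$ so that $(d_{\nu|1},\dots,d_{\nu|i})\equiv_{C}b_{<i}$ for $\nu\in\omega^{i}$, and $\{\varphi(x,d_{\nu^{\frown}u})\mid u<\omega\}$ is $k$-inconsistent for $\nu\in\omega^{<n}$. For $\eta\in\omega^{n}$ put $b_{i}^{\eta}=d_{\eta|(i+1)}$ and $b^{\eta}=(b_{i}^{\eta})_{i<n}$. This $n$-dimensional array satisfies:
\begin{itemize}
\item[(i)] $b^{\eta}\equiv_{C}b$ for all $\eta$.
\item[(ii)] When $\eta(i)$ varies and the other coordinates of $\eta$ are fixed, the formulas $\varphi(x,b_{i}^{\eta})$ are $k$-inconsistent.
\end{itemize}
For each direction in turn, view the array as a sequence of hyperplanes, and extract from it a $C$-indiscernible sequence indexed by $\Qq$. Each extraction preserves (i), (ii) and indiscernibility in the directions already treated. We obtain an array $(b^{\eta})_{\eta\in\Qq^{n}}$ which satisfies (i), (ii) and:
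\begin{itemize}
\item[(iii)] The type of $(b^{\eta_{0}},\dots,b^{\eta_{r}})$ over $C$ is the same for all $\eta_{0},\dots,\eta_{r}$ which increase strictly in every coordinate.
\end{itemize}

Let $\delta_{t}=(t,\dots,t)$. The sequence $(b^{\delta_{t}})_{t<\omega}$ is $C$-indiscernible, so by (i) it is enough to show that the formulas $\bigvee_{i<n}\varphi(x,b_{i}^{\delta_{t}})$, $t<K$, are jointly inconsistent. If not, there are $i_{t}<n$ such that $\{\varphi(x,b_{i_{t}}^{\delta_{t}})\mid t<K\}$ is consistent. For rational $u\in[0,1)$, let $\delta_{t,u}$ be the result of adding $u$ to coordinate $i_{t}$ of $\delta_{t}$. Consider the array whose row $t$ is $(b_{i_{t}}^{\delta_{t,u}})_{u}$, for $t<K$. Its rows are $k$-inconsistent by (ii), and its paths are consistent by (iii). This contradicts the choice of $K$.
\end{proof}

\begin{defn}
Let $1\le K<\omega$. A \emph{$K$-system} consists of a set $B$, a formula $\varphi(x,y)\in L(B)$ and a family $(a_{s})_{s\in X}$ with $X$ infinite, such that:
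\begin{enumerate}
\item $\{\varphi(x,a_{s})\mid s\in X\}$ is consistent;
\item for every finite non-empty $U\subseteq X$, the formula $\bigvee_{s\in U}\varphi(x,a_{s})$ $K$-divides over $Ba_{X\setminus U}$.
\end{enumerate}
\end{defn}

There are no $1$-systems, since a formula which $1$-divides is inconsistent.

\begin{lem}\label{lem:main}
(The main lemma) If there is a $K$-system for some $K$, then $T$ is not \NTP{}.
\end{lem}

\begin{proof}
Among all systems, for all sets and formulas, choose a $K$-system $(B,\varphi,(a_{s})_{s\in X})$ with $K$ minimal. Then $K\ge2$. For $w=(w_{1},\dots,w_{K-1})$ put
\[
\Phi(x,w)=\bigwedge_{1\le t<K}\varphi(x,w_{t}),\qquad
\psi(y;z,w)=\varphi(z,y)\wedge\neg\exists x\,\bigl(\varphi(x,y)\wedge\Phi(x,w)\bigr).
\]
We will show that $\psi$ has \TP{}, with $y$ as the object variable. The reason for inconsistency will be the following one, which is familiar from the two-formula description of SOP$_{3}$ in \cite{Sh96}:
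\begin{equation}\label{eq:inconsistent}
\text{if }\Phi(c',d)\text{ holds, then }\psi(y;c,d)\wedge\psi(y;c',d')\text{ is inconsistent.}
\end{equation}
Indeed, the second formula gives $\varphi(c',y)$, so $x=c'$ contradicts the first.

\begin{claim*}
Let $W,S_{1},\dots,S_{m}$ be pairwise disjoint finite subsets of $X$. Then there are $c_{j},d_{j}$ for $1\le j\le m$ such that:
\begin{itemize}
\item[(a)] $\psi(a_{s};c_{j},d_{j})$ holds for $s\in S_{j}$;
\item[(b)] $\Phi(c_{l},d_{j})$ holds for $j<l$;
\item[(c)] $\varphi(c_{j},a_{s})$ holds for $s\in W$.
\end{itemize}
\end{claim*}

We prove the claim by induction on $m$, for all choices of the sets at once. For $m=0$ there is nothing to do. Assume it for $m$, and let $m+1$ sets $S_{0},S_{1},\dots,S_{m}$ be given together with $W$. The new pair will be $(c_{0},d_{0})$. Put
\[
Y=X\setminus(W\cup S_{0}\cup\dots\cup S_{m}),\qquad B'=Ba_{W}a_{S_{1}}\dots a_{S_{m}}.
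\]
Let $\bar{x}=(x_{1},\dots,x_{m})$. Let $\rho(\bar{x})\in L(B')$ say that there exist $d_{1},\dots,d_{m}$ such that (a)--(c) hold for $W,S_{1},\dots,S_{m}$ with $x_{j}$ in place of $c_{j}$. Put
\[
\chi(\bar{x},y)=\rho(\bar{x})\wedge\bigwedge_{1\le l\le m}\varphi(x_{l},y).
\]
(For $m=0$, read $\chi$ as a tautology.) The induction hypothesis, applied with finitely many elements of $Y$ added to $W$, shows that $\{\chi(\bar{x},a_{s})\mid s\in Y\}$ is consistent.

By minimality of $K$, the triple $(B',\chi,(a_{s})_{s\in Y})$ is not a $(K-1)$-system. So there is a finite non-empty $V\subseteq Y$ such that $\bigvee_{s\in V}\chi(\bar{x},a_{s})$ does not $(K-1)$-divide over $B'a_{Y\setminus V}$. Let $U=S_{0}\cup V$, and note that $B'a_{Y\setminus V}=Ba_{X\setminus U}$. Since we started with a $K$-system, there is a sequence $(a_{U}^{t})_{t<\omega}$, indiscernible over this set, such that $a_{U}^{0}=a_{U}$ and
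\begin{equation}\label{eq:K}
\bigwedge_{t<K}\ \bigvee_{s\in U}\varphi(x,a_{s}^{t})\quad\text{is inconsistent.}
\end{equation}
By the choice of $V$ and indiscernibility, the $K-1$ formulas $\bigvee_{s\in V}\chi(\bar{x},a_{s}^{t})$, $1\le t<K$, have a common realization $(c_{1},\dots,c_{m})$. For each such $t$ pick $s_{t}\in V$ for which $\chi(c_{1},\dots,c_{m},a_{s_{t}}^{t})$ holds, and set
\[
d_{0}=(a_{s_{1}}^{1},\dots,a_{s_{K-1}}^{K-1}).
\]
As $K\ge2$, the formula $\rho(c_{1},\dots,c_{m})$ holds, and it provides $d_{1},\dots,d_{m}$. By the definition of $\chi$ we also have $\Phi(c_{l},d_{0})$ for $1\le l\le m$. Finally, let $c_{0}$ realize $\{\varphi(x,a_{s})\mid s\in X\}$. Then (b) and (c) hold. For $s\in S_{0}$ the formula $\varphi(x,a_{s})\wedge\Phi(x,d_{0})$ implies the formula in \eqref{eq:K}, so it is inconsistent. Thus (a) holds for $j=0$ as well, and the claim is proved.

Now fix $m,N<\omega$, and choose distinct indices $s_{\eta}\in X$ for $\eta\in\{1,\dots,m\}^{N}$. For each $i<N$ apply the claim to $W=\emptyset$ and $S_{j}=\{s_{\eta}\mid\eta(i)=j\}$, and call the resulting pairs $(c_{i,j},d_{i,j})$. By (b) and \eqref{eq:inconsistent}, the formulas $\psi(y;c_{i,j},d_{i,j})$, $1\le j\le m$, are pairwise inconsistent for each $i$. By (a), the tuple $a_{s_{\eta}}$ realizes $\{\psi(y;c_{i,\eta(i)},d_{i,\eta(i)})\mid i<N\}$. The formula $\psi$ does not depend on $m$ or $N$, so it has \TP{} by compactness.
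\end{proof}

\begin{thm}\label{thm:resilient}
The following are equivalent for any theory $T$:
\begin{enumerate}
\item $T$ is \NTP{}.
\item If $\varphi(x,y)\in L(B)$, $k<\omega$, $X$ is infinite, and $\varphi(x,a_{s})$ $k$-divides over $Ba_{\neq s}$ for every $s\in X$, then $\{\varphi(x,a_{s})\mid s\in X\}$ is inconsistent.
\item For every set $A$, tuple $c$ and family $(a_{s})_{s\in X}$ with $|X|>|T|+|c|$, there is $s\in X$ such that $c\ind^{d}_{Aa_{\neq s}}a_{s}$.
\item $T$ is resilient.
\end{enumerate}
\end{thm}

\begin{proof}
(1) $\Rightarrow$ (2): Take a counterexample to (2), and let $K$ be given by Lemma \ref{lem:disjunction} for $\varphi$ and $k$. For finite non-empty $U\subseteq X$, that lemma applies to $C=Ba_{X\setminus U}$ and any enumeration of $a_{U}$. So we have a $K$-system, contradicting Lemma \ref{lem:main}.

(2) $\Rightarrow$ (3): Suppose that there is no such $s$. For each $s$ choose $\varphi_{s}\in L$, $k_{s}<\omega$, a finite set $F_{s}\subseteq X\setminus\{s\}$ and a finite tuple $b_{s}$ from $Aa_{s}a_{F_{s}}$, such that $\varphi_{s}(c,b_{s})$ holds and $\varphi_{s}(x,b_{s})$ $k_{s}$-divides over $Aa_{\neq s}$. There are distinct $s_{0},s_{1},\dots$ on which $(\varphi_{s},k_{s},|F_{s}|)$ takes a constant value $(\varphi,k,r)$. Colour a pair $i<j$ according to whether $s_{i}\in F_{s_{j}}$ and whether $s_{j}\in F_{s_{i}}$. On an infinite homogeneous set both answers are negative, because the sets $F_{s}$ have size $r$. So we have an infinite $Y\subseteq X$ such that $b_{s'}\subseteq Aa_{\neq s}$ for all distinct $s,s'\in Y$. The family $(b_{s})_{s\in Y}$ contradicts (2).

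(3) $\Rightarrow$ (4): Let $(a_{i})_{i\in\Zz}$ and $\varphi$ contradict resilience, with $\varphi(x,a_{0})$ $k$-dividing over $a_{\neq0}$. Take an indiscernible sequence $(a_{s}')$ of length $|T|^{+}$ with the same Ehrenfeucht--Mostowski type. By compactness, each $\varphi(x,a_{s}')$ $k$-divides over $a_{\neq s}'$, and these formulas have a common realization $c$. This contradicts (3).

(4) $\Rightarrow$ (1) is Fact \ref{fac:resilient}.
\end{proof}

\section{On witnesses and strictly non-forking sequences}

The first two statements of this section hold in any theory and over any set.

\begin{prop}\label{prop:wisi}
A witness independent family over $A$ is strictly independent over $A$.
\end{prop}

\begin{proof}
It is enough to treat a finite family $(a_{i})_{i<n}$. Let $I_{i}$ be mutually indiscernible witnesses starting with $a_{i}$, and let $J_{i}$ be arbitrary $A$-indiscernible sequences starting with $a_{i}$. We exchange the $I_{i}$ for the $J_{i}$ one at a time.

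Suppose that $I_{0}',\dots,I_{n-1}'$ are mutually indiscernible over $A$, with $I_{i}'\equiv_{Aa_{i}}J_{i}$ for $i<m$ and $I_{i}'\equiv_{Aa_{i}}I_{i}$ for $i\ge m$. Then $I_{m}'$ is a witness, so $I_{\neq m}'\ind^{d}_{A}a_{m}$ by Observation \ref{obs:witness}. The sequences $I_{\neq m}'$ are mutually indiscernible over $Aa_{m}$. Lemma \ref{lem:add}, with $b=a_{m}$, $J=J_{m}$ and $e$ empty, produces the same situation with $m+1$ in place of $m$.
\end{proof}

\begin{cor}\label{cor:witness}
The terms of a witness over $A$ are strictly independent over $A$.
\end{cor}

\begin{proof}
Extend the witness $(a_{s})_{s\in X}$ to an $A$-indiscernible sequence indexed by $X\times\omega$ in the lexicographic order, with $a_{s}$ in position $(s,0)$. The blocks $\{s\}\times\omega$ are mutually indiscernible witnesses, so Proposition \ref{prop:wisi} applies.
\end{proof}

\begin{rem}
Witnesses which are not indiscernible are also considered in \cite{KU}. For those the corollary fails for a trivial reason. In the theory of an equivalence relation with infinitely many classes, all infinite, take pairwise inequivalent elements and add a second element to one of the classes.
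\end{rem}

For resilient theories and extension bases, the equivalence of (1) and (3) below is in \cite[Theorem 5.2]{KU} and \cite[Section 4]{BYC}.

\begin{thm}\label{thm:witness}
($T$ \NTP{}) Let $A$ be any set and $I=(a_{s})$ an infinite $A$-indiscernible sequence. The following are equivalent:
\begin{enumerate}
\item $I$ is a witness over $A$.
\item $I$ is strictly independent over $A$.
\item $I$ is weakly independent over $A$.
\end{enumerate}
\end{thm}

\begin{proof}
We know that (1) $\Rightarrow$ (2) $\Rightarrow$ (3). Assume (3), and suppose that $\varphi(x,a_{s})$ $k$-divides over $A$ for one, hence every, $s$. By Fact \ref{fac:basic}(1) it $k$-divides over $Aa_{\neq s}$. So Theorem \ref{thm:resilient}(2) applies.
\end{proof}

The hypothesis is optimal. If $T$ is not \NTP{}, then over some model there is a Morley sequence of a strictly invariant type which is not a witness \cite{Ch14}, and such a sequence is strictly independent by \cite[Lemma 3.11]{KU}.

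The next lemma is the form in which we use local character. It produces many copies of a configuration over a fixed tuple $b$, so that one of them is unaffected by whatever parameters are added later. Selecting a good term from a long sequence is also the idea behind \cite[Corollary 6.13]{KU}.

\begin{lem}\label{lem:copies}
($T$ \NTP{}) Let $A$ be any set, and let $b$ and $\bar{e}=(e_{0},\dots,e_{m})$ be tuples. Assume:
\begin{itemize}
\item[$(*)$] For every $d$ there is $\bar{e}'\equiv_{Ab}\bar{e}$ such that $\bar{e}'\ind_{A}bd$, and $de_{\neq i}'\ind^{d}_{A}e_{i}'$ for $1\le i\le m$.
\end{itemize}
Then for every cardinal $\lambda$ there is a tuple $E$ with $E\ind_{A}b$ and the following property. For every $c$ with $|c|\le\lambda$, there is $\bar{e}'\equiv_{Ab}\bar{e}$ in $E$ such that $ce_{\neq i}'\ind^{d}_{A}e_{i}'$ for $1\le i\le m$.
\end{lem}

\begin{proof}
Let $\kappa=(|T|+\lambda)^{+}$. Choose $\bar{e}^{t}$ for $t<\kappa$ by applying $(*)$ to $d=\bar{e}^{<t}$, and let $E=\bar{e}^{<\kappa}$. Base monotonicity, left transitivity and finite character give $\bar{e}^{\ge t}\ind_{A}b\bar{e}^{<t}$ for every $t$. In particular $E\ind_{A}b$.

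Given $c$, Theorem \ref{thm:resilient}(3) yields $t$ with $c\ind^{d}_{A\bar{e}^{\neq t}}\bar{e}^{t}$. Fix $1\le i\le m$. By $(*)$, by the previous paragraph and by the choice of $t$, respectively, we have
\[
\bar{e}^{<t}e_{\neq i}^{t}\ind^{d}_{A}e_{i}^{t},\qquad
\bar{e}^{>t}\ind^{d}_{A\bar{e}^{<t}e_{\neq i}^{t}}e_{i}^{t},\qquad
c\ind^{d}_{A\bar{e}^{\neq t}e_{\neq i}^{t}}e_{i}^{t},
\]
where the last two use base monotonicity. Left transitivity gives $ce_{\neq i}^{t}\ind^{d}_{A}e_{i}^{t}$. So $\bar{e}'=\bar{e}^{t}$ works.
\end{proof}

The following theorem is due to Shelah \cite{Sh09} for dependent theories, and to Kaplan and Usvyatsov \cite{KU} for simple ones.

\begin{thm}\label{thm:shelah}
(Shelah's Lemma for \NTP{} theories) Suppose that $T$ is \NTP{} and $A$ is any set. Let $(a_{i})$ be a sequence such that $a_{i}\ind^{\st}_{A}a_{<i}$ for every $i$, except possibly the first. Then $(a_{i})$ is strictly independent over $A$.
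\end{thm}

\begin{proof}
It is enough to treat finite sequences. We prove the following by induction on $n\ge1$; the theorem is the case where $e$ is empty.
\begin{quote}
Suppose that $a_{i}\ind^{\st}_{A}a_{<i}$ for $0<i<n$, that $e\ind_{A}a_{<n}$, and that $I_{i}$ is an $A$-indiscernible sequence starting with $a_{i}$ for $i<n$. Then there are $I_{i}'\equiv_{Aa_{i}}I_{i}$ which are mutually indiscernible over $Ae$.
\end{quote}
For $n=1$ this is Fact \ref{fac:basic}(1). Assume it for $n$, and let $a_{\le n}$, $e$ and $I_{\le n}$ be given.

We check $(*)$ of Lemma \ref{lem:copies} for $b=a_{<n}$ and $(e_{0},e_{1})=(e,a_{n})$. Given $d$, choose $a_{n}'\equiv_{Ab}a_{n}$ with $a_{n}'\ind_{A}bd$ and $bd\ind^{d}_{A}a_{n}'$. By extension, choose $e'$ with $e'a_{n}'\equiv_{Ab}ea_{n}$ and $e'\ind_{A}ba_{n}'d$. Base monotonicity and left transitivity give both $e'a_{n}'\ind_{A}bd$ and $bde'\ind^{d}_{A}a_{n}'$, as needed.

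Let $E$ be given by the lemma for $\lambda$ the length of the tuple $I_{<n}$. As $E\ind_{A}a_{<n}$, the induction hypothesis lets us assume that $I_{0},\dots,I_{n-1}$ are mutually indiscernible over $AE$. There is $e'a_{n}'\equiv_{Ab}ea_{n}$ in $E$ with $I_{<n}e'\ind^{d}_{A}a_{n}'$. Apply an automorphism over $Ab$ taking $e'a_{n}'$ to $ea_{n}$. The images $I_{i}'$ of the $I_{i}$, $i<n$, satisfy $I_{i}'\equiv_{Aa_{i}}I_{i}$, they are mutually indiscernible over $Aea_{n}$, and $eI_{<n}'\ind^{d}_{A}a_{n}$. Lemma \ref{lem:add} completes the step.
\end{proof}

With Theorem \ref{thm:witness} we get:

\begin{cor}
($T$ \NTP{}) Over any set, an infinite indiscernible strictly non-forking sequence is a witness.
\end{cor}

\section{Symmetry of strict non-forking}

We come to the main theorem, which we prove first for arbitrary families. By Fact \ref{fac:forkdiv}, weak independence in its statement can be read with either forking or dividing.

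\begin{thm}\label{thm:families}
($T$ \NTP{}) Let $A$ be an extension base and $(a_{i})_{i\in X}$ a family of tuples. The following are equivalent:
\begin{enumerate}
\item The family is strictly independent over $A$.
\item The family is witness independent over $A$.
\item For all tuples $c_{i}$, $i\in X$, there are $c_{i}'\equiv_{Aa_{i}}c_{i}$ such that $(a_{i}c_{i}')_{i\in X}$ is weakly independent over $A$.
\item There are $(|T|+|Aa_{i}|)^{+}$-saturated models $M_{i}\supseteq Aa_{i}$ such that $M_{\neq i}\ind_{A}M_{i}$ for all $i\in X$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) $\Leftrightarrow$ (2) follows from Fact \ref{fac:witness} and Proposition \ref{prop:wisi}.

(1) $\Rightarrow$ (3): Let $L_{i}=(a_{i}^{t}c_{i}^{t})_{t<\omega}$ be a witness over $A$ starting with $a_{i}c_{i}$. After moving each $L_{i}$ by an automorphism over $Aa_{i}$, we may assume that the sequences $(a_{i}^{t})_{t<\omega}$ are mutually indiscernible over $A$. Then the $a$-part of every path through the $L_{i}$ realizes $\tp(a_{X}/A)$. By Fact \ref{fac:extract} and an automorphism over $A$, there are $L_{i}'\equiv_{A}L_{i}$, mutually indiscernible over $A$, whose first terms have the form $a_{i}c_{i}'$. Thus $c_{i}'\equiv_{Aa_{i}}c_{i}$, and Observation \ref{obs:witness} gives weak independence.

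(3) $\Rightarrow$ (4): Let $c_{i}$ enumerate a sufficiently saturated model containing $Aa_{i}$.

(4) $\Rightarrow$ (1): We may assume that $X$ is finite. We prove the following by induction on $n$.
\begin{quote}
For $i<n$, let $M_{i}\supseteq Aa_{i}$ be saturated as in (4), and let $I_{i}$ be an $A$-indiscernible sequence starting with $a_{i}$. If $eM_{\neq i}\ind^{d}_{A}M_{i}$ for all $i<n$, then there are $I_{i}'\equiv_{Aa_{i}}I_{i}$ which are mutually indiscernible over $Ae$.
\end{quote}
The case $n=0$ is empty. Assume the statement for $n$, and let $M_{0},\dots,M_{n}$ and $e$ be given. Put $b=a_{0}$ and $\bar{e}=(e_{0},\dots,e_{n})=(e,M_{1},\dots,M_{n})$.

We check $(*)$ of Lemma \ref{lem:copies}. Given $d$, consider the following set of conditions on a tuple $z$:
\begin{itemize}
\item $z\equiv_{Ab}d$;
\item $\neg\varphi(\bar{e};b,z)$, whenever $\varphi\in L(A)$ and $\varphi(\bar{x};b,d)$ divides over $A$;
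\item $\neg\theta(z,e_{\neq i};e_{i})$, whenever $1\le i\le n$, $\theta\in L(A)$ and $\theta(z,x_{\neq i};e_{i})$ divides over $A$.
\end{itemize}
Finitely many of these conditions involve only a finite part of $z$. Realize the type over $Ab$ of the corresponding part of $d$ inside $M_{0}$. This realization satisfies the conditions, because $\bar{e}\ind^{d}_{A}M_{0}$ and $M_{0}e_{\neq i}\ind^{d}_{A}e_{i}$. So the whole set has a realization $d'$. We have $de$-type equality $d'\equiv_{Ab}d$, together with $d'e_{\neq i}\ind^{d}_{A}e_{i}$ for $1\le i\le n$ and, by Fact \ref{fac:forkdiv}, $\bar{e}\ind_{A}bd'$. An automorphism over $Ab$ taking $d'$ to $d$ now gives $(*)$.

Let $E$ be given by the lemma for $\lambda$ the length of the tuple $I_{0}$. As $E\ind_{A}a_{0}$, we may assume that $I_{0}$ is indiscernible over $AE$. Take the copy $\bar{e}'$ in $E$ provided for $c=I_{0}$, and move it to $\bar{e}$ by an automorphism over $Aa_{0}$. The image $I_{0}'\equiv_{Aa_{0}}I_{0}$ is indiscernible over $AeM_{1}\dots M_{n}$, and
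\[
eI_{0}'\,(M_{j})_{j\neq0,i}\ind^{d}_{A}M_{i}\qquad(1\le i\le n).
\]
By the induction hypothesis, with $eI_{0}'$ in place of $e$, there are $I_{i}'\equiv_{Aa_{i}}I_{i}$ for $1\le i\le n$ which are mutually indiscernible over $AeI_{0}'$. Given a path through $I_{0}',\dots,I_{n}'$, we can replace its last $n$ entries by $a_{1},\dots,a_{n}$, and then its first entry by $a_{0}$, without changing its type over $Ae$. Fact \ref{fac:extract} completes the step.
\end{proof}

\begin{thm}\label{thm:pairs}
(Symmetry of strict non-forking) Suppose that $T$ is \NTP{} and $A$ is an extension base. The following are equivalent for tuples $a,b$:
\begin{enumerate}
\item $a\ind^{\st}_{A}b$.
\item The pair $(a,b)$ is strictly independent over $A$.
\item The pair $(a,b)$ is witness independent over $A$.
\item $b\ind^{\st}_{A}a$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) $\Rightarrow$ (2) is Theorem \ref{thm:shelah} for the sequence $(b,a)$, and (2) $\Leftrightarrow$ (3) is part of Theorem \ref{thm:families}. Assume (2) and let $d$ be given. By Theorem \ref{thm:families}(3) and Fact \ref{fac:forkdiv}, there is $d'\equiv_{Ab}d$ with $a\ind_{A}bd'$ and $bd'\ind_{A}a$. Moving $d'$ to $d$ over $Ab$ proves (1). Since (2) is symmetric in $a$ and $b$, it is also equivalent to (4).
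\end{proof}

\begin{rem}\label{rem:base}
The assumption on $A$ is necessary. Suppose that $\tp(a/A)$ forks over $A$, and let $b$ be the empty tuple or an element of $A$. Then (2) and (4) hold, while (1) fails.
\end{rem}

For dependent theories, \cite[Theorem 6.8]{KU} has one more equivalent condition, namely $a\ind^{\ist}_{A}b$. This clause does not extend to any other \NTP{} theory.

\begin{prop}\label{prop:nip}
($T$ \NTP{}) The relations $\ind^{\st}$ and $\ind^{\ist}$ agree over every model if and only if $T$ is dependent.
\end{prop}

\begin{proof}
One direction is in \cite{KU}. For the other, let $\varphi(x,y)$ have the independence property, and pass to an expansion with Skolem functions. Let $G$ be the countable random ordered bipartite graph, with sides $P$ and $Q$. By \cite[Proposition 5.2]{CPT}, there are tuples indexed by the vertices of $G$ such that $\varphi$ holds exactly on the edges, and the type of any finitely many of the tuples in the expansion depends only on the quantifier-free type of their indices.

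Every countable ordered bipartite graph embeds in $G$. So we may restrict to the following subgraph. Each side has order type $\omega+\omega+\omega^{*}$, and we call the middle copy of $\omega$ its \emph{inner} part. The edges are exactly those joining an inner vertex of $P$ to an even-numbered inner vertex of $Q$. Write $(a_{t})_{t<\omega}$ and $(b_{t})_{t<\omega}$ for the inner tuples of the two sides. Let $M\models T$ be the reduct of the Skolem hull of the remaining tuples.

The outer vertices are isolated. Hence $b_{0}\equiv_{M}b_{1}$, and the sequences $I=(a_{t})_{t<\omega}$ and $J=(b_{2t}b_{2t+1})_{t<\omega}$ are mutually indiscernible over $M$. Moreover, $\tp(a_{\neq t}/Ma_{t})$ is finitely satisfiable in $M$. Indeed, a formula involves only finitely many outer vertices. So the relevant $a_{u}$ with $u<t$ can be moved into the left outer part, and those with $u>t$ into the right outer part, without changing the quantifier-free type of the indices. The same argument applies to $J$. Thus $I$ and $J$ are weakly independent over $M$, and by Theorem \ref{thm:witness} they are witnesses.

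By Theorem \ref{thm:pairs}, $a_{0}\ind^{\st}_{M}b_{0}b_{1}$. But $\varphi(a_{0},b_{0})\wedge\neg\varphi(a_{0},b_{1})$ holds, so $\tp(a_{0}/Mb_{0}b_{1})$ has no global $M$-invariant extension.
\end{proof}

\section{\label{sec:example}Two-sided non-forking in real closed fields}

We now show that weak independence does not imply strict independence, even for a pair over a model of an o-minimal theory.

\begin{thm}\label{thm:example}
There are a real closed field $M$ and triples $\bar{a},\bar{b}$ in an elementary extension such that $\tp(\bar{a}/M\bar{b})$ and $\tp(\bar{b}/M\bar{a})$ are both finitely satisfiable in $M$, but $(\bar{a},\bar{b})$ is not strictly independent over $M$. In particular $\bar{a}\ind_{M}\bar{b}$ and $\bar{b}\ind_{M}\bar{a}$, while neither type is strictly non-forking over $M$.
\end{thm}

The triples will be $\bar{a}=(a,\alpha,g)$ and $\bar{b}=(b,\beta,d)$, with $g,d>0$, and they will satisfy
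\begin{equation}\label{eq:incidence}
|ab+\alpha+\beta|<gd.
\end{equation}
The obstruction is that this approximate incidence cannot hold between two copies of $\bar{a}$ with disjoint intervals $(a-g,a+g)$ and two copies of $\bar{b}$ with disjoint intervals $(b-d,b+d)$. We obtain the type of $(\bar{a},\bar{b})$ as a double limit of tuples from $M$.

Choose algebraically independent real numbers $e_{i},f_{i},r_{i}$, $i<\omega$, with $0<r_{i}<-e_{i}f_{i}$. Let $F_{N}$ be the real closure in $\Rr$ of $\Qq(e_{i},f_{i},r_{i}\mid i<N)$. Let $M_{N}$ be the real closed field of Puiseux series over $F_{N}$ in a positive infinitesimal $\eps$, and let $M=\bigcup_{N}M_{N}$. For non-zero $c\in M$, write $v(c)\in\Qq$ for the exponent of its leading term.

Let $\rho=\sqrt{2}$ and $\sigma=\sqrt{3}$. Choose strictly increasing sequences of rationals $\rho_{i}\to\rho$ and $\sigma_{i}\to\sigma$, and put $\tau_{i}=\rho_{i}+\sigma_{i}$. Choose rationals $\gamma_{n}<\tau_{n}-\sigma$ and $\delta_{n}<\tau_{n}-\rho$ with $\gamma_{n}\to\rho$ and $\delta_{n}\to\sigma$. Then $\gamma_{n}<\rho$ and $\delta_{m}<\sigma$, so
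\begin{equation}\label{eq:exponents}
\gamma_{n}+\delta_{m}<\tau_{\min(n,m)}\qquad\text{for all }n,m.
\end{equation}
Put $u_{i}=e_{i}\eps^{\rho_{i}}$, $w_{i}=f_{i}\eps^{\sigma_{i}}$ and $z_{i}=r_{i}\eps^{\tau_{i}}$, and define elements of $M_{n}$ by
\[
a_{n}=\sum_{i<n}u_{i},\qquad b_{n}=\sum_{i<n}w_{i},\qquad\alpha_{n}=\sum_{i<n}(z_{i}-u_{i}b_{i}),\qquad\beta_{n}=-a_{n}b_{n}-\alpha_{n}.
\]
Let $\bar{a}_{n}=(a_{n},\alpha_{n},\eps^{\gamma_{n}})$, $\bar{b}_{m}=(b_{m},\beta_{m},\eps^{\delta_{m}})$ and $h_{n,m}=a_{n}b_{m}+\alpha_{n}+\beta_{m}$. Since $h_{n,m}=(a_{n}-a_{m})b_{m}+\alpha_{n}-\alpha_{m}$, we have
\[
h_{n,m}=\begin{cases}
\phantom{-}\sum_{m\le i<n}\bigl(z_{i}-u_{i}(b_{i}-b_{m})\bigr) & \text{if }n>m,\\[2pt]
-\sum_{n\le i<m}\bigl(z_{i}+u_{i}(b_{m}-b_{i})\bigr) & \text{if }n<m.
\end{cases}
\]
The leading term is $r_{m}\eps^{\tau_{m}}$ in the first case and $-(r_{n}+e_{n}f_{n})\eps^{\tau_{n}}$ in the second. Therefore
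\begin{equation}\label{eq:h}
h_{n,m}>0\quad\text{and}\quad v(h_{n,m})=\tau_{\min(n,m)}\qquad\text{whenever }n\neq m.
\end{equation}

\begin{lem}\label{lem:limit}
For every polynomial $P$ over $M$, the sign of $P(\bar{a}_{n},\bar{b}_{m})$ is the same for all sufficiently large distinct $n,m$.
\end{lem}

\begin{proof}
Assume that $P\neq0$. Substituting $\beta=h-ab-\alpha$, write
\[
P=\sum_{i,j,l}P_{ijl}(a,b,\alpha)\,h^{i}g^{j}d^{l},
\]
where the sum is finite and each $P_{ijl}$ which occurs is a non-zero polynomial over some fixed $M_{N}$.

For $n,m>N$, the three elements
\[
(a_{n}-a_{N})\eps^{-\rho_{N}},\qquad(b_{m}-b_{N})\eps^{-\sigma_{N}},\qquad h_{n,N}\,\eps^{-\tau_{N}}
\]
have leading terms $e_{N}$, $f_{N}$ and $r_{N}$. They are obtained from $(a_{n},b_{m},\alpha_{n})$ by an invertible affine change of variables over $M_{N}$ which does not depend on $n,m$. In the new variables $P_{ijl}$ becomes $\eps^{\lambda_{ijl}}Q$, where $\lambda_{ijl}\in\Qq$ and the least valuation of a coefficient of $Q$ is $0$. The reduction $\bar{Q}$ of $Q$ is a non-zero polynomial over $F_{N}$, so $\bar{Q}(e_{N},f_{N},r_{N})\neq0$. Hence $P_{ijl}(a_{n},b_{m},\alpha_{n})$ has leading term $\bar{Q}(e_{N},f_{N},r_{N})\eps^{\lambda_{ijl}}$, independently of $n,m>N$.

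By \eqref{eq:h}, for distinct $n,m>N$ each summand of $P(\bar{a}_{n},\bar{b}_{m})$ therefore has a fixed sign, and has valuation $\lambda_{ijl}+i\tau_{\min(n,m)}+j\gamma_{n}+l\delta_{m}$. The difference between the valuations of two summands has the form
\[
\lambda+i\tau_{\min(n,m)}+j\gamma_{n}+l\delta_{m},\qquad\lambda\in\Qq,\quad(i,j,l)\in\Zz^{3}\setminus\{0\}.
\]
As $n,m\to\infty$ this tends to $\lambda+(i+j)\rho+(i+l)\sigma$. If the limit is not zero, the difference eventually has the sign of the limit. If the limit is zero, then $\lambda=0$ and $j=l=-i\neq0$, because $1,\rho,\sigma$ are linearly independent over $\Qq$. In this case the difference has the sign of $i$ by \eqref{eq:exponents}. So eventually one fixed summand has strictly least valuation, and it determines the sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $p(\bar{x},\bar{y})$ be the set of formulas over $M$ which hold of $(\bar{a}_{n},\bar{b}_{m})$ for all sufficiently large distinct $n,m$. By Lemma \ref{lem:limit} and quantifier elimination, $p$ is a complete type. Let $\bar{a}=(a,\alpha,g)$ and $\bar{b}=(b,\beta,d)$ realize it. Then $g,d>0$, and \eqref{eq:incidence} holds by \eqref{eq:exponents} and \eqref{eq:h}.

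Let $\chi(\bar{x},\bar{y})\in p$, and choose $N$ such that $\chi(\bar{a}_{n},\bar{b}_{m})$ holds for all distinct $n,m\ge N$. Then $\chi(\bar{a}_{N},\bar{y})$ and $\chi(\bar{x},\bar{b}_{N})$ belong to $p$. So both types in the statement are finitely satisfiable in $M$.

Next, the interval $[a-g,a+g]$ contains no element of $M$. Indeed, let $c\in M_{N}$. For $n>N$ the coefficient of $\eps^{\rho_{N}}$ in $a_{n}$ is $e_{N}\notin F_{N}$, so $v(a_{n}-c)\le\rho_{N}$. This is less than $\gamma_{n}$ for large $n$, whence $|a-c|>g$. It follows that $a-g\equiv_{M}a+g$. Iterating an automorphism over $M$ which takes $a-g$ to $a+g$, we obtain conjugates of $\bar{a}$ whose intervals are consecutive. By Ramsey and compactness, there is an $M$-indiscernible sequence $I=(a^{t},\alpha^{t},g^{t})_{t<\omega}$ starting with $\bar{a}$ such that
\[
a^{1}-a^{0}\ge g^{0}+g^{1}.
\]
In the same way there is an $M$-indiscernible sequence $J=(b^{t},\beta^{t},d^{t})_{t<\omega}$ starting with $\bar{b}$ such that $b^{1}-b^{0}\ge d^{0}+d^{1}$.

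If $(\bar{a},\bar{b})$ were strictly independent over $M$, we could take $I$ and $J$ to be mutually indiscernible over $M$. Then $h^{tu}=a^{t}b^{u}+\alpha^{t}+\beta^{u}$ would satisfy $|h^{tu}|<g^{t}d^{u}$ for all $t,u$, and so
\[
(a^{1}-a^{0})(b^{1}-b^{0})=h^{11}-h^{10}-h^{01}+h^{00}<(g^{0}+g^{1})(d^{0}+d^{1}),
\]
a contradiction. The last assertion of the theorem follows from Theorem \ref{thm:pairs}.
\end{proof}

\section{\label{sec:problems}Problems}

The conclusions of Theorems \ref{thm:resilient} and \ref{thm:witness} characterize \NTP{}. We have not determined whether the same is true of Theorem \ref{thm:families}. By Proposition \ref{prop:wisi}, strict independence and witness independence agree over a set exactly when every tuple starts a witness over it. This suggests the following.

\begin{problem}
Suppose that over every model every tuple starts a witness. Is $T$ necessarily \NTP{}?
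\end{problem}

\begin{problem}
Is strict non-forking symmetric over models in every theory in which forking equals dividing over models?
\end{problem}

\end{document}
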